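\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\title{Marked length spectrum rigidity for Sinai billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{int}

\begin{document}

\begin{abstract}
We prove that a two-dimensional Sinai billiard is determined up to isometry by the marked lengths of its periodic orbits. No symmetry, analyticity or finite horizon is assumed. In every dimension, we prove that a flat torus with convex scatterers is determined by the marked length spectrum of its double, and that it is the unique minimizer of volume among Riemannian metrics whose marked length spectrum is at least as large.
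\end{abstract}

\maketitle

\section{Introduction}

The \emph{marked length spectrum} $l_Y$ of a compact length space $Y$ assigns to each free homotopy class of loops the infimum of the lengths of its members. When $Y$ is a nonpositively curved surface with singularities, the shortest loop in a class often runs into the singular set, and it is then not an orbit of the geodesic flow. Rigidity theorems for such surfaces generally use the lengths of these singular loops together with all the others. For the dynamics, the natural problem is the following.

\begin{ques}
Is a singular space determined by the marked lengths of the periodic orbits of its geodesic flow?
\end{ques}

\noindent The best known instance concerns dispersing billiards, and we settle it here in dimension two.

A \emph{table} of dimension $n\geq 2$ is a space $Q=(\R^n\setminus\bigcup_a \Int O_a)/\Lambda$. Here $\Lambda$ is a lattice, and the \emph{scatterers} $O_a$ form a nonempty, locally finite, $\Lambda$-invariant family of pairwise disjoint convex bodies with $C^1$ boundary. It is a \emph{Sinai table} if the boundaries are $C^2$ with positive curvature. The horizon may be finite or infinite.

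For a compact Riemannian manifold $Q$ with boundary, let $DQ$ be the \emph{double}, made of two copies of $Q$ glued along the \emph{fold} $\partial Q$. We write $l_Q$ for $l_{DQ}$. A \emph{marking} is a homeomorphism $Q\to Q'$. It identifies the free homotopy classes of the two doubles, so that $l_Q$ and $l_{Q'}$ can be compared. A geodesic of $DQ$ is \emph{regular} if it is nowhere tangent to the fold. Regular geodesics are exactly the billiard trajectories without grazing collisions, lifted so as to change sheet at each collision, and a periodic trajectory closes up in $DQ$ after one or two periods. Our main result is the following.

\begin{theorem}\label{main thm}
Let $Q$ and $Q'$ be two-dimensional Sinai tables, identified by a marking. Assume that $l_Q(\gamma)=l_{Q'}(\gamma)$ for every class $\gamma$ which is represented by a regular closed geodesic of $DQ$. Then $Q$ is isometric to $Q'$.
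\end{theorem}

The double of a two-dimensional Sinai table is locally $\mathrm{CAT}(0)$, so a periodic orbit is shortest in its class. Hence Theorem \ref{main thm} contains the usual form of the statement: \emph{if the periodic orbits of two Sinai billiards lie in the same classes and have the same lengths, then the tables are isometric.}

The theorem follows from two results of independent interest. The first holds in all dimensions and puts no condition on the competing metric.

\begin{theorem}\label{volume thm}
Let $Q'$ be a table of dimension $n\geq 2$. Let $Q$ be a compact manifold with $C^1$ boundary and a smooth Riemannian metric, identified with $Q'$ by a marking. If $l_Q\geq l_{Q'}$, then $\vol(Q)\geq\vol(Q')$. If in addition the volumes are equal, then $Q$ is isometric to $Q'$.
\end{theorem}

Applying this in both directions gives a rigidity theorem in every dimension.

\begin{corollary}\label{all dim}
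Two tables of dimension $n\geq 2$ with $l_Q=l_{Q'}$ are isometric.
\end{corollary}

The second result says that in dimension two the periodic orbits already determine all of $l_Q$. The terms in it are recalled in \S\ref{sec:currents} and \S\ref{sec:liou}.

\begin{theorem}\label{current thm}
Let $Q$ be a two-dimensional Sinai table, and let $\mu$ be a geodesic current on $DQ$ with $i(\mu,\gamma)=l_Q(\gamma)$ for every regular closed geodesic $\gamma$. Then $\mu$ is the Liouville current of $Q$.
\end{theorem}

Its proof also applies to surfaces with cone points. Let $\mathscr{M}_{npc}(S)$ be the set of metrics on a closed orientable surface $S$ which are Riemannian of nonpositive curvature away from finitely many cone points of angle $>2\pi$. Constantine \cite{con} proved that two such metrics with the same marked length spectrum are isometric by an isometry isotopic to the identity. In negative curvature the geodesics through cone points turn out to be unnecessary.

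\begin{corollary}\label{cone cor}
Let $g_1,g_2\in\mathscr{M}_{npc}(S)$, where $S$ has genus at least two and the curvature of $g_1$ is bounded above by a negative constant. Assume that $l_{g_1}(\gamma)=l_{g_2}(\gamma)$ for every closed $g_1$-geodesic $\gamma$ which avoids the cone points. Then $g_1$ is isometric to $g_2$ by an isometry isotopic to the identity.
\end{corollary}

For $n\geq3$, Corollary \ref{all dim} uses the lengths of all classes, including those whose shortest representative creeps along a scatterer. We do not know whether the billiard orbits alone suffice in those dimensions.

Marked length spectrum rigidity was conjectured for negatively curved manifolds in \cite{bk}. Otal \cite{otal} and Croke \cite{croke} proved it for surfaces. It was extended to nonpositively curved surfaces by Croke, Fathi and Feldman \cite{cff}, and to Anosov surfaces by Guillarmou, Lefeuvre and Paternain \cite{glp}. Cone points were treated by Hersonsky and Paulin \cite{hp}, Duchin, Leininger and Rafi \cite{dlr}, Bankovic and Leininger \cite{bl}, and Constantine \cite{con}. For higher dimensions see \cite{ham,gl}. Volume inequalities like the one in Theorem \ref{volume thm} were proved for closed surfaces by Croke and Dairbekov \cite{cd} and by Cossarini and Sabourau \cite{cs}.

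For open dispersing billiards, B\'alint, De Simoi, Kaloshin and Leguil \cite{bdkl} recovered the curvatures at period two orbits and the Lyapunov exponents of periodic orbits. De Simoi, Kaloshin and Leguil \cite{dkl} proved rigidity for analytic tables of that type, under symmetry and genericity assumptions. The work closest to ours is that of Finamore and Leguil \cite{fl}. They adapted Otal's method to the $\mathrm{CAT}(0)$ geometry of two-dimensional Sinai tables with finite horizon. They proved rigidity for an \emph{enriched} spectrum, which also records the lengths of closed curves that are not billiard orbits. Theorem \ref{main thm} removes the enrichment and the horizon assumption, and Corollary \ref{all dim} removes the restriction on dimension for enriched data.

The proof of Theorem \ref{current thm} starts from a closing lemma in the style of Katok \cite{katok}. Combined with Otal's method of recovering cross ratios from lengths \cite{otal2}, it shows that $\mu$ agrees with the Liouville current on a set of full Liouville measure. The difference is then a positive current, and it must vanish. The proof of Theorem \ref{volume thm} is independent of this. We attach to each point of $Q$ a function on the unit sphere which plays the role of its support function in $Q'$. The construction is modelled on Ma\~n\'e's action potential \cite{mane}. We then average this function, as Burago and Ivanov do for flat metrics \cite{bi1,bi2}. The new point is that the law of reflection forces the resulting map to send the boundary into the scatterers.

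\section{Geodesics in the double of a Sinai table}\label{sec:geodesics}

In this section $Q$ is a two-dimensional Sinai table, $S=DQ$, $\Gamma=\pi_1(S)$, and $X$ is the universal cover of $S$. The surface $S$ is closed and orientable, of genus at least two.

The space $Q$ is locally $\mathrm{CAT}(0)$ \cite{abb}. Since the scatterers are convex, a short arc of $\partial Q$ is the shortest path in $Q$ between its endpoints. By the gluing and Cartan--Hadamard theorems \cite[II.11.1, II.4.1]{bh}, $X$ is $\mathrm{CAT}(0)$. It is also Gromov hyperbolic, and $\partial X=\partial\Gamma$ is a circle. The fold lifts to a family of disjoint geodesics of $X$, the \emph{walls}.

A geodesic is straight away from the walls. If it meets a wall transversally, it crosses it, and its projection to $Q$ is reflected. If it is tangent to a wall, then on either side of that point it follows the wall or a tangent line. Almost every unit vector $v$ generates a regular geodesic $\gamma_v$, and the resulting flow $\phi_t$ preserves the Liouville measure \cite[Ch.~2]{cm}. We write $v^\pm\in\partial X$ for the endpoints of $\gamma_v$. They depend continuously on $v$ among regular vectors.

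Fix $\tau\in(0,1/10)$ such that distinct scatterers in $\R^2$ are more than $10\tau$ apart. Their curvature $\kappa$ lies in an interval $[\kappa_-,\kappa_+]$ with $\kappa_->0$. At a collision, $\varphi$ denotes the angle with the normal, and an \emph{$\alpha$-collision} is one with $\cos\varphi\geq\alpha$. Given a regular geodesic $\gamma$ and any complete geodesic $\sigma$ of $X$, we write
\[ \delta(s)=d(\gamma(s),\sigma). \]
This is a convex function of $s$. The next two lemmas give what we need to know about it.

\begin{lem}\label{lem:contract}
For each $\alpha>0$ there are $\theta<1$ and $r_0>0$ such that the following holds. If $\gamma$ has an $\alpha$-collision at time $t$, and $\delta\leq r_0$ on $[t-2\tau,t+2\tau]$, then
\[ \delta(t)\leq\theta\max\{\delta(t-\tau),\delta(t+\tau)\}. \]
\end{lem}

\begin{proof}
If $r_0$ is small, $\sigma$ contains a straight segment close in position and direction to $\gamma[t-2\tau,t-\tau/4]$. So it meets the wall transversally near $\gamma(t)$ and is reflected there. Let $J$ be the solution of the linearized billiard equation along $\gamma$ given by the position and direction of $\sigma$ at time $t-\tau$. It is continuous, it is affine on each side of $t$, and $J'$ jumps at $t$ by $2\kappa J(t)/\cos\varphi$. Thus
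\[ J(t-\tau)+J(t+\tau)=(2+2\kappa\tau/\cos\varphi)J(t). \]
In particular $M=|J(t-\tau)|+|J(t+\tau)|$ is a norm on the solutions, and $|J(t)|\leq M/(2+2\kappa_-\tau)$.

Reflection is a $C^1$ map, uniformly so near $\alpha$-collisions. Therefore $\delta(s)=|J(s)|+o(M)$ for $s=t\pm\tau$ and $s=t\pm\tau/2$, uniformly as $r_0\to0$. By convexity,
\[ 2\delta(t)\leq\delta(t-\tfrac\tau2)+\delta(t+\tfrac\tau2)\leq \frac M2+|J(t)|+o(M)\leq\Big(\frac12+\frac1{2+2\kappa_-\tau}+o(1)\Big)M. \]
The constant on the right is less than one, and $M=(1+o(1))(\delta(t-\tau)+\delta(t+\tau))$.
\end{proof}

\begin{lem}\label{lem:clear}
For almost every $v$ and every $\lambda>0$ there is $c>0$ such that the following holds for $\gamma=\gamma_v$, all $\sigma$ and all $t\in\R$. If $\delta\leq ce^{-\lambda|t|}$ on $[t-2,t+2]$, then $\sigma$ is not tangent to a wall at any point within distance $1$ of $\gamma(t)$.
\end{lem}

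\begin{proof}
Call an \emph{$r$-tangency} of $\gamma$ either a collision with $\cos\varphi\leq\sqrt r$, or the point of closest approach of a free flight to a scatterer which its line misses by at most $r$. The lines in $\R^2$ which meet or miss a given scatterer in this way have measure $O(r)$. So the vectors in $T^1S$ having an $r$-tangency during a given unit time interval have measure $O(r)$. By the Borel--Cantelli lemma, for almost every $v$ and every $\lambda>0$ there is $c_1>0$ such that $\gamma_v$ has no $c_1e^{-\lambda|t|}$-tangency at any time $t$.

Now suppose that $\delta\leq r$ on $[t-2,t+2]$, with $r$ small, and that $\sigma$ is tangent to a wall within distance $1$ of $\gamma(t)$. By convexity we can parametrize $\sigma$ so that $d(\gamma(s),\sigma(s))\leq3r$ on $[t-2,t+2]$. If the tangency is at $\sigma(t_0)$, then $\sigma(t_0+s)$ is within $\kappa_+s^2$ of the wall for $|s|\leq\tau$. Hence $\gamma$ is within $Cr$ of the wall during $[t_0-\sqrt r,t_0+\sqrt r]$. This interval contains at most one collision. So for a time $\sqrt r$ the trajectory runs along a line while staying within $Cr$ of a scatterer $O$.

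If the line misses $O$, it misses it by at most $Cr$. If it meets $O$ at an angle $\varphi$, then the distance to $O$ along the line is convex, with slope at least $\cos\varphi$ in absolute value outside $O$. So $\cos\varphi\leq C\sqrt r$. In both cases $\gamma$ has an $O(r)$-tangency within time $O(\sqrt r)$ of $t_0$. For $r=ce^{-\lambda|t|}$ with $c$ small, this contradicts the first paragraph.
\end{proof}

Fix a base point $o\in X$. For a sequence $g_j\in\Gamma$ and $\eta\neq\xi$ in $\partial X$, write $g_j\to(\eta,\xi)$ if $g_j^{-1}o\to\eta$ and $g_jo\to\xi$. This does not depend on $o$ or on the metric on $S$. In that case $g_j\to\xi$ uniformly on compact subsets of $(X\cup\partial X)\setminus\{\eta\}$. It follows that the repelling and attracting fixed points of $g_j$ tend to $\eta$ and $\xi$, and that $g_j^ko\to\xi$ uniformly in $k\geq1$. It also follows that
\begin{equation}\label{eqn:product}
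g_j\to(\eta,\xi),\quad h_j\to(\eta',\xi'),\quad \eta\neq\xi',\quad \eta'\neq\xi\qquad\Longrightarrow\qquad g_jh_j\to(\eta',\xi).
\end{equation}
Call $g\in\Gamma$ \emph{regular} if it translates a regular geodesic.

\begin{prop}\label{prop:closing}
Almost all of $T^1X$ is covered by countably many Borel sets $K$ with the following properties.
\begin{itemize}
\item[(1)] There are disjoint closed arcs $U,W\subset\partial X$ with $v^-\in U$ and $v^+\in W$ for all $v\in K$.
\item[(2)] For each $v\in K$ there is a sequence $g_j(v)\to(v^-,v^+)$ in $\Gamma$.
\item[(3)] For any $k\geq 1$ and $v_1,\dots,v_k\in K$, the product $g_j(v_1)\cdots g_j(v_k)$ is regular for all large $j$.
\end{itemize}
\end{prop}

\begin{proof}
Lines of irrational slope are dense in the torus, so almost every trajectory has a collision. By the ergodic theorem, almost every trajectory then has, for some $\alpha>0$, a positive frequency of $\alpha$-collisions in both directions of time. So almost all of $T^1X$ is covered by countably many $\Gamma$-invariant Borel sets $A$, each with constants $\alpha,\beta,c>0$ such that for $v\in A$:
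\begin{itemize}
\item each of $[0,t]$ and $[-t,0]$ contains at least $\beta t-1/c$ times of $\alpha$-collision, for all $t\geq0$;
\item Lemma \ref{lem:clear} holds with constant $c$ and $\lambda=\beta\log(1/\theta)$, where $\theta$ is given by Lemma \ref{lem:contract}.
\end{itemize}

Fix such an $A$. We claim that there is $r>0$ with the following property.
\begin{quote}
$(*)$ If $v,\phi_Tv\in A$ with $T>0$, and $d(\gamma_v(s),\sigma)\leq r$ for $s\in[-3,T+3]$, then $\sigma$ is not tangent to a wall within distance $1$ of $\gamma_v[0,T]$.
\end{quote}
Take $r\leq r_0$ and $s\in[0,T]$. By convexity, $\delta$ is non-increasing on $[-1,s]$ or non-decreasing on $[s,T+1]$. In the first case each $\alpha$-collision time $t\in[0,s-\tau]$ gives $\delta(t+\tau)\leq\delta(t)\leq\theta\delta(t-\tau)$, by Lemma \ref{lem:contract}. The intervals $[t-\tau,t+\tau]$ are disjoint, so $\delta(s)\leq Cre^{-\lambda s}$, where $C$ depends only on $A$. The second case is symmetric. Thus, enlarging $C$,
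\[ \delta(s)\leq Cr\max\{e^{-\lambda s},e^{-\lambda(T-s)}\}\qquad\text{for } s\in[-2,T+2]. \]
For small $r$, Lemma \ref{lem:clear} applied to $v$ on the first half of the segment, and to $\phi_Tv$ on the second half, proves $(*)$.

Let $v_0\in A$. No other geodesic has the same endpoints as $\gamma_{v_0}$. Otherwise the two would bound a flat strip, and nearby parallels in that strip would contradict Lemma \ref{lem:contract}. By compactness there are disjoint closed arcs $U$ and $W$, neighborhoods of $v_0^-$ and $v_0^+$, such that every geodesic from $U$ to $W$ passes within $r/2$ of each point of $\gamma_{v_0}[-3,3]$. Choose a neighborhood $B$ of $v_0$ such that every $v\in A\cap B$ has $v^-\in\Int U$, $v^+\in\Int W$ and $d(\gamma_v(s),\gamma_{v_0}(s))\leq r/2$ for $|s|\leq3$. Countably many such $B$ cover $A$.

Let $K$ be the set of $v\in A\cap B$ for which there are $T_j\to\infty$ and $g_j(v)\in\Gamma$ such that $g_j(v)^{-1}\phi_{T_j}v$ lies in $A\cap B$ and tends to $v$. By Poincar\'e recurrence, $K$ has full measure in $A\cap B$. Properties (1) and (2) are immediate.

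For (3), write $g_{(i)}=g_j(v_i)$, let $T_{(i)}$ be the corresponding return time, and let $\sigma$ be an axis of $g=g_{(1)}\cdots g_{(k)}$. By \eqref{eqn:product}, for large $j$ every cyclic permutation of this product has its repelling fixed point in $U$ and its attracting fixed point in $W$. Put $h_i=g_{(1)}\cdots g_{(i-1)}$. Then $h_i^{-1}\sigma$ is a geodesic from $U$ to $W$ for $1\leq i\leq k+1$. So $\sigma$ passes within $r$ of $h_i\gamma_{v_i}(s)$ for $|s|\leq3$ and for $|s-T_{(i)}|\leq3$, and by convexity for all $s$ in between.

By $(*)$, $\sigma$ has no tangency within distance $1$ of the segments $h_i\gamma_{v_i}[0,T_{(i)}]$. These segments and their translates by powers of $g$ form a bi-infinite chain within distance $r$ of $\sigma$, and each ends within $r$ of the start of the next. Every point of $\sigma$ is therefore within distance $1$ of the chain. Hence $\sigma$ is regular.
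\end{proof}

\section{Geodesic currents}\label{sec:currents}

Let $\mathscr G$ be the space of unordered pairs of distinct points of $\partial\Gamma$. A \emph{geodesic current} is a $\Gamma$-invariant Radon measure on $\mathscr G$ (see \cite{bonahon}). Two elements of $\mathscr G$ \emph{cross} if they are linked on the circle. For $g\in\Gamma$, the \emph{intersection number} $i(\mu,g)$ is the $\mu$-measure of a fundamental domain for the action of $g$ on the elements of $\mathscr G$ which cross its pair of fixed points.

Let $\nu$ be a difference of two currents, and define $i(\nu,g)$ by linearity. Call a point of $\partial\Gamma$ \emph{generic} if the pairs containing it form a null set for both currents. All but countably many points are generic. The next lemma is a version of Otal's computation of cross ratios \cite{otal2} which uses only a few prescribed classes.

\begin{lem}\label{lem:box}
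Let $U$ and $W$ be disjoint closed arcs, and let $\eta,\eta'\in U$ and $\xi,\xi'\in W$ be generic. Suppose that $g_j\to(\eta,\xi)$ and $h_j\to(\eta',\xi')$, and that
\[ i(\nu,g_j)=i(\nu,h_j)=i(\nu,g_jh_j)=0 \]
for all large $j$. Then $\nu([\eta,\eta']\times[\xi,\xi'])=0$, where the intervals are taken in $U$ and $W$.
\end{lem}

\begin{proof}
Use an auxiliary hyperbolic metric on $S$ to identify $\mathscr G$ with the set of lines in $\mathbb H^2$. Choose $o\in\mathbb H^2$ so that the lines through $o$ form a null set for both currents. For $x,y\in\Gamma o$, let $d_\nu(x,y)$ be the $\nu$-measure of the set of lines separating $x$ from $y$. For $x,y$ in $\Gamma o$, or distinct in $\partial\Gamma$, let $(x|y)$ be the $\nu$-measure of the set of lines separating $o$ from both $x$ and $y$. For $x,y\in\Gamma o$ we have
\begin{equation}\label{eqn:gromov}
d_\nu(x,y)=d_\nu(o,x)+d_\nu(o,y)-2(x|y).
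\end{equation}
If $x$ and $y$ tend to distinct generic points, the lines counted by $(x|y)$ stay in a compact subset of $\mathscr G$. By dominated convergence, $(x|y)$ then tends to its value at the limit points.

Moving the base point to the axis of $g$ changes $d_\nu(o,g^ko)$ by a bounded amount, so $i(\nu,g)=\lim_k d_\nu(o,g^ko)/k$. By invariance and \eqref{eqn:gromov},
\[ d_\nu(o,g^{k+1}o)-d_\nu(o,g^ko)=d_\nu(o,go)-2(g^{-1}o\,|\,g^ko). \]
Take $g=g_j$ and average over $k$. Since $i(\nu,g_j)=0$ and $g_j^ko\to\xi$ uniformly in $k\geq1$, we find that $d_\nu(o,g_jo)\to2(\eta|\xi)$. In the same way, using \eqref{eqn:product}, $d_\nu(o,h_jo)\to2(\eta'|\xi')$ and $d_\nu(o,g_jh_jo)\to2(\eta'|\xi)$. On the other hand, \eqref{eqn:gromov} gives
\[ d_\nu(o,g_jh_jo)=d_\nu(o,g_jo)+d_\nu(o,h_jo)-2(g_j^{-1}o\,|\,h_jo). \]
Passing to the limit,
\begin{equation}\label{eqn:cross}
(\eta|\xi)+(\eta'|\xi')-(\eta|\xi')-(\eta'|\xi)=0.
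\end{equation}

Let $I$ be the arc of the circle which a given line separates from $o$. That line contributes
\[ (1_I(\eta)-1_I(\eta'))\,(1_I(\xi)-1_I(\xi')) \]
to the left side of \eqref{eqn:cross}. Apart from a null set of lines, this is nonzero exactly when the line has one endpoint in $[\eta,\eta']$ and the other in $[\xi,\xi']$. Its value is then $\pm1$, with a sign which depends only on the cyclic order of the four points. So the left side of \eqref{eqn:cross} is $\pm\nu([\eta,\eta']\times[\xi,\xi'])$.
\end{proof}

\section{The Liouville current}\label{sec:liou}

We return to the setting of \S\ref{sec:geodesics}. The Liouville measure induces a measure on the unoriented regular geodesics of $X$. On those crossing a curve with arc length parameter $s$ at angle $\psi\in(0,\pi)$, it is $\frac12\sin\psi\,d\psi\,ds$. This formula is valid also when the curve is an arc of a wall.

\begin{defn}
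The \emph{Liouville current} $L_Q$ is the push-forward of this measure to $\mathscr G$ by the map taking a geodesic to its endpoints.
\end{defn}

Each point of $X$ is joined to a given point of $\partial X$ by exactly one ray. By Fubini's theorem, the pairs containing a given point are therefore $L_Q$-null.

\begin{prop}\label{prop:length}
For every $g\in\Gamma$ we have $i(L_Q,g)=l_Q(g)$. Moreover, every element of $\mathscr G$ is crossed by a set of positive $L_Q$-measure.
\end{prop}

\begin{proof}
Any geodesic $\sigma$ of $X$ is a locally finite union of straight segments and arcs of walls. Almost every regular geodesic which meets $\sigma$ does so transversally. It then meets $\sigma$ only once and shares no endpoint with it, by the uniqueness of segments and rays in $X$. So their endpoints are linked. Conversely, geodesics with linked endpoints meet. Integrating $\frac12\sin\psi\,d\psi\,ds$ shows that the geodesics crossing a segment of $\sigma$ have measure equal to its length. This proves the second statement, and the first follows by taking a fundamental segment of an axis of $g$.
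\end{proof}

\begin{proof}[Proof of Theorem \ref{current thm}]
Let $\nu=\mu-L_Q$. By Proposition \ref{prop:length}, $i(\nu,g)=0$ for every regular $g\in\Gamma$.

Take the sets $K$ of Proposition \ref{prop:closing}. Almost every vector has generic endpoints. Passing to countably many subsets, we may assume that each $K$ is compact and that all of its vectors have generic endpoints. Let $K^-\subset U$ and $K^+\subset W$ be the compact sets of backward and forward endpoints of $K$.

For $v_1,\dots,v_4\in K$, put $g_j=g_j(v_3)g_j(v_1)$ and $h_j=g_j(v_4)g_j(v_2)$. By \eqref{eqn:product}, $g_j\to(v_1^-,v_3^+)$ and $h_j\to(v_2^-,v_4^+)$. For large $j$ the elements $g_j$, $h_j$ and $g_jh_j$ are regular. By Lemma \ref{lem:box}, $\nu(I\times J)=0$ whenever $I\subset U$ and $J\subset W$ are closed arcs with endpoints in $K^-$ and $K^+$ respectively.

A compact subset of $K^\pm$ is a decreasing intersection of finite disjoint unions of such arcs, possibly degenerate. So $\nu$ vanishes on the product of any compact subset of $K^-$ with any compact subset of $K^+$. Hence $\mu$ and $L_Q$ have the same restriction to $K^-\times K^+$. These countably many sets cover a set of full $L_Q$-measure. Therefore $\mu\geq L_Q$, that is, $\nu$ is a positive measure.

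Suppose that $\ell$ lies in the support of $\nu$. By Proposition \ref{prop:length}, $\ell$ is crossed by $\{v^-,v^+\}$ for some $v$ in one of the sets $K$. For large $j$ the element $g_j(v)$ is regular, and its fixed points cross $\ell$, and hence cross every element of a neighborhood of $\ell$. Then $i(\nu,g_j(v))>0$, a contradiction. So $\nu=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cone cor}]
Every $g\in\mathscr M_{npc}(S)$ has a Liouville current $L_g$, defined as above from the geodesics avoiding the cone points, and $i(L_g,\cdot)=l_g$ \cite[\S4]{con}. Let $X$ be the universal cover of $(S,g_1)$. It is $\mathrm{CAT}(-k^2)$ for some $k>0$. Call a geodesic regular if it avoids the cone points, and fix any $\tau\in(0,1/10)$.

The conclusion of Lemma \ref{lem:contract} holds at every time $t$, by comparison with the plane of curvature $-k^2$. Lemma \ref{lem:clear} holds with passage through a cone point in place of tangency, because the vectors passing within $r$ of a cone point in unit time have measure $O(r)$. The proofs of Proposition \ref{prop:closing} and Theorem \ref{current thm} therefore apply, with the times in $3\tau\Z$ in the role of the $\alpha$-collisions. They give $L_{g_2}=L_{g_1}$. Thus $l_{g_1}=l_{g_2}$, and the theorem of \cite{con} quoted in the introduction completes the proof.
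\end{proof}

\section{Support functions}\label{sec:support}

From now on $n\geq2$ is arbitrary, $Q$ and $Q'$ are as in Theorem \ref{volume thm}, and $l_Q\geq l_{Q'}$. Write $Q'=\tilde Q'/\Lambda$, where $\tilde Q'=\R^n\setminus\bigcup_a\Int O_a$. Through the marking, $\tilde Q'$ corresponds to a cover $\tilde Q$ of $Q$ with deck group $\Lambda$, whose action we write as $y\mapsto y+\lambda$. Let $\partial_a$ be the boundary component of $\tilde Q$ corresponding to $\partial O_a$, and write $O_{a+\lambda}=O_a+\lambda$. The support functions $h_a(w)=\max_{x\in O_a}\la x,w\ra$ satisfy
\begin{equation}\label{eqn:support}
h_{a+\lambda}(w)=h_a(w)+\la\lambda,w\ra.
\end{equation}

\begin{defn}
A \emph{chain} from $(y,e)$ to $(y',e')$ in $\tilde Q\times S^{n-1}$ consists of a path $c$ in $\tilde Q$ from $y$ to $y'$, a list of $p\geq0$ components $\partial_{a_1},\dots,\partial_{a_p}$ which $c$ touches in this order, and unit vectors $e=e_0,e_1,\dots,e_p=e'$. Its \emph{cost} is
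\[ \mathrm{length}(c)+\sum_{j=1}^ph_{a_j}(e_j-e_{j-1}). \]
\end{defn}

Repetitions in the list are allowed. The hypothesis on lengths is used only in the following lemma. Its proof unfolds the table along a tree, in the spirit of \cite{bfk}.

\begin{lem}\label{lem:cycle}
Every chain from $(y,e)$ to $(y+\lambda,e)$ has cost at least $\la\lambda,e\ra$.
\end{lem}

\begin{proof}
If $p=0$, the path $c$ closes up in one sheet of $DQ$. Any loop in the corresponding class of $DQ'$ projects to a loop in $\R^n/\Lambda$ in the class $\lambda$. So $\mathrm{length}(c)\geq|\lambda|\geq\la\lambda,e\ra$.

Let $p\geq1$. Continue the chain periodically, with $a_{j+p}=a_j+\lambda$ and $e_{j+p}=e_j$. We claim that for every $\epsilon>0$ there are points $x_j\in O_{a_j}$ with
\begin{equation}\label{eqn:polygon}
x_{j+2p}=x_j+2\lambda,\qquad\sum_{j=1}^{2p}|x_{j+1}-x_j|\leq2\,\mathrm{length}(c)+\epsilon.
\end{equation}
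If all the $a_j$ are equal, then $\lambda=0$ and we take all the $x_j$ equal. Otherwise we take $x_j=x_{j+1}$ whenever $a_j=a_{j+1}$, and so it is enough to prove the claim when $a_j\neq a_{j+1}$ for all $j$.

Let $G$ be the free product of groups $\{1,s_a\}$ of order two, one for each scatterer. Form a space $\hat Q$ from $\tilde Q\times G$ by gluing $(z,u)$ to $(z,us_a)$ for $z\in\partial_a$. This is a covering space of $DQ$. The copies of $\tilde Q$ are the vertices of a tree, the Cayley graph of $G$. The glued boundary components are its edges, and each of them separates $\hat Q$. The marking identifies $\hat Q$ with the analogous cover $\hat Q'$ of $DQ'$.

Lift the periodic path to $\hat Q$, changing copies at each listed contact. The lift is invariant under a deck transformation, and it projects to a loop in $DQ$ of length $2\,\mathrm{length}(c)$, made of two periods. Since $a_j\neq a_{j+1}$, the lift follows a bi-infinite line in the tree, whose edges are labelled by the $a_j$.

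As $l_Q\geq l_{Q'}$, the corresponding class in $DQ'$ contains a loop of length at most $2\,\mathrm{length}(c)+\epsilon$. Lifting the homotopy gives a lift of this loop to $\hat Q'$ which is invariant under the same deck transformation. It runs between the two ends of the same line, so it crosses each edge of that line. The first times at which it meets these edges are ordered and periodic. Projecting the points so obtained to $\tilde Q'\subset\R^n$ gives \eqref{eqn:polygon}.

By \eqref{eqn:support} and $e_p=e_0$, the second period of the chain has the same cost as the first. Summation by parts gives
\begin{align*}
\sum_{j=1}^{2p}h_{a_j}(e_j-e_{j-1})&\geq\sum_{j=1}^{2p}\la x_j,e_j-e_{j-1}\ra
=2\la\lambda,e\ra-\sum_{j=1}^{2p}\la x_{j+1}-x_j,e_j\ra\\
&\geq2\la\lambda,e\ra-2\,\mathrm{length}(c)-\epsilon.
\end{align*}
Divide by two and let $\epsilon\to0$.
\end{proof}

We can now construct a substitute on $\tilde Q$ for the function $\la y,e\ra$ on $\tilde Q'$.

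\begin{prop}\label{prop:P}
There is a locally bounded Borel function $P:\tilde Q\times S^{n-1}\to\R$ such that:
\begin{itemize}
\item[(1)] $P(\cdot,e)$ is $1$-Lipschitz for the length metric of $\tilde Q$;
\item[(2)] $P(y+\lambda,e)=P(y,e)+\la\lambda,e\ra$ for all $\lambda\in\Lambda$;
\item[(3)] $P(y,e)-P(y,e')\leq h_a(e-e')$ for all $y\in\partial_a$ and all $e,e'$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $(y_*,e_*)$. Let $P(y,e)$ be the infimum of
\[ \la\lambda,e_*\ra+\text{cost} \]
over all $\lambda\in\Lambda$ and all chains from $(y_*+\lambda,e_*)$ to $(y,e)$. Such chains exist, because $\tilde Q$ is connected and has nonempty boundary. By Lemma \ref{lem:cycle}, $P(y_*,e_*)\geq0$. The point $(y,e)$ can be joined to and from $(y_*,e_*)$ by chains of locally bounded cost. Concatenating with these shows that $P$ is finite and locally bounded.

Appending a path to a chain gives (1), and appending a change from $e'$ to $e$ at $y\in\partial_a$ gives (3). By \eqref{eqn:support}, translating a chain by $\lambda$ adds $\la\lambda,e-e_*\ra$ to its cost, which gives (2). Finally, for $e\neq e_*$ the function $P(y,\cdot)$ is an infimum of continuous functions of $e$. Together with (1), this shows that $P$ is Borel.
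\end{proof}

\section{Building the isometry}\label{sec:isometry}

Let $de$ be the rotation invariant probability measure on $S^{n-1}$, so that the functions $\sqrt n\,\la e,w\ra$ are orthonormal as $w$ runs over an orthonormal basis. Define
\[ f:\tilde Q\to\R^n,\qquad f(y)=n\int P(y,e)\,e\,de. \]
By Proposition \ref{prop:P}, $f$ is Lipschitz and $f(y+\lambda)=f(y)+\lambda$. It has two further properties. The first is the estimate of Burago and Ivanov.

\begin{lem}\label{lem:jac}
At almost every point, $|\det df|\leq1$, with equality only if $df$ is a linear isometry.
\end{lem}

\begin{proof}
By the theorems of Rademacher and Fubini, for almost every $y$ the function $P(\cdot,e)$ is differentiable at $y$ for almost every $e$. At such $y$ we may differentiate under the integral. If $w_1,\dots,w_n$ is an orthonormal basis at $y$, Bessel's inequality gives
\[ \sum_j|df(w_j)|^2=\sum_j\Big|n\int\partial_{w_j}P(y,e)\,e\,de\Big|^2\leq n\int|\nabla P(y,e)|^2\,de\leq n. \]
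Now apply the inequality of arithmetic and geometric means to the squares of the singular values of $df$.
\end{proof}

\begin{lem}\label{lem:boundary}
For every $a$ we have $f(\partial_a)\subset O_a$.
\end{lem}

\begin{proof}
Let $y\in\partial_a$ and let $w$ be a unit vector. Write $\bar e=e-2\la e,w\ra w$ for the reflection of $e$ in $w^\perp$, and let $H=\{e:\la e,w\ra>0\}$. For $e\in H$, Proposition \ref{prop:P}(3) gives
\[ P(y,e)-P(y,\bar e)\leq2\la e,w\ra h_a(w). \]
Reflection preserves $de$, so
\[ \la f(y),w\ra=n\int_H\big(P(y,e)-P(y,\bar e)\big)\la e,w\ra\,de\leq2n\,h_a(w)\int_H\la e,w\ra^2\,de=h_a(w). \]
This holds for all $w$, and $O_a$ is convex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume thm}]
The map $f$ descends to a map $Q\to T=\R^n/\Lambda$, which we also call $f$. Orient $Q$ by the marking, and use the marking to view $f$ as a continuous map on $Q'$. By Lemma \ref{lem:boundary} and convexity, it extends over each scatterer to a map of that scatterer into itself. The result is a map $T\to T$ whose lift commutes with $\Lambda$. So it is homotopic to the identity and has degree one.

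All preimages of a point of $\Int Q'$ lie in $\Int Q$, so $f$ has degree one over every such point. The area formula for Lipschitz maps and Lemma \ref{lem:jac} give
\[ \vol(Q')=\int_{f^{-1}(\Int Q')}\det df\leq\vol(Q). \]

Suppose that equality holds. Then $f^{-1}(\Int Q')$ has full measure in $Q$, and $df$ is an orientation preserving isometry almost everywhere. So $df$ equals its cofactor matrix, which is weakly divergence free for any Lipschitz map. The coordinates of $f$ are thus weakly harmonic, hence smooth, and $f$ is an orientation preserving local isometry on $\Int Q$.

In particular $f$ is open on $\Int Q$. If an interior point were sent into a scatterer, then a set of positive measure would be as well. Hence $f(\Int Q)\subset\Int Q'$. As the degree is one, each point of $\Int Q'$ has exactly one preimage. So $f:\Int Q\to\Int Q'$ is an isometry, and it extends to the metric completions $Q$ and $Q'$.
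\end{proof}

\begin{proof}[Proof of Corollary \ref{all dim}]
Theorem \ref{volume thm} applies with the two tables in either order. So their volumes are equal, and therefore they are isometric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
Use the marking to regard $L_{Q'}$ as a geodesic current on $DQ$. By Proposition \ref{prop:length} and the hypothesis,
\[ i(L_{Q'},\gamma)=l_{Q'}(\gamma)=l_Q(\gamma) \]
for every regular closed geodesic $\gamma$ of $DQ$. Theorem \ref{current thm} gives $L_{Q'}=L_Q$. By Proposition \ref{prop:length} again, $l_Q=l_{Q'}$ on all classes, and Corollary \ref{all dim} completes the proof.
\end{proof}

\end{document}
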